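# Approximating the Values of Undiscounted Stochastic Games Is in UEOPL

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that approximating the value of a two-player zero-sum stochastic game with simultaneous moves reduces in polynomial time to Unique End of Potential Line, for both limit-average and parity objectives. The numbers of states, actions and requested digits are all part of the input. These problems therefore lie in PPAD ∩ PLS, and their gap versions are solved by languages in UP ∩ coUP. The best earlier bounds known to us use nondeterminism together with an NP oracle, even for reachability objectives. In a way that resembles Exact Real Computation, we access magnitudes only through their exponents and never compare real numbers exactly. We describe a game by subtraction-free equations in the exponents of its value differences and action weights. These equations have a unique solution, with a singly exponential condition number, which can be tracked as a precision parameter grows.

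*Key words and phrases:* Stochastic Games, Concurrent Parity Games, Total Search Problems, Exact Real Computation, Precision Embedding, Path Following.

## 1. Introduction

A stochastic game [Sha53] is played by two opponents on a finite set of states. In each round they choose actions simultaneously, and the two actions determine a reward and a distribution for the next state. In game theory the standard undiscounted payoff is the long-run average reward [Gil57, MN81]. In verification it is a reachability or parity condition [dAM04]. In either case every state has a value, which may be irrational, and the basic computational task is to approximate it.

For simple stochastic games, where the players take turns, the value has short certificates [Con92]. The same is true of approximate values under a discount factor written in binary [EY10]. Undiscounted games with simultaneous moves are harder to certify. Nearly optimal play may require doubly exponentially small probabilities [HKM09], which have exponentially many digits. One can guess such probabilities in floating-point notation, but one must then check that the opponent has no good reply. Existing methods leave this check to an NP oracle. Whether the oracle can be removed, even for reachability, is raised as an open question in [ACSS24].

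We remove the oracle for reachability, parity and limit-average objectives. Moreover, our certificate is unique, and it is the end of a path along which one can step in polynomial time. This places the problems in the class UEOPL, which is the bound proved in [FGMS20] for simple stochastic games.

### 1.1. Related Works

An NP ∩ coNP bound for approximating concurrent reachability games was announced in [CMJ04], but its proof turned out to be incorrect; see [EY08, HKM09]. The problem is in PSPACE, and exact comparison of the value with a rational number is at least as hard as the square-root sum problem [EY08]. Polynomial-time algorithms are known when the number of states is fixed [HKL+11, Oli21].

The closest work is that of Frederiksen and Miltersen [FM13]. They introduced floating-point strategies to the problem and placed the approximation of reachability values in TFNP[NP]. Bounds with an NP oracle were later obtained for limit-average objectives by Bose, Ibsen-Jensen and Totzke [BIT24], and for parity objectives by Asadi, Chatterjee, Saona and Svoboda [ACSS24]. These works rely on the stability of values under small *relative* changes of the probabilities [Sol03], and so do we. The passage from undiscounted games to doubly exponentially small discount rates is also known [HKL+11, ACSS24].

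For discount factors written in binary, approximation is in PPAD [EY10], in PLS [EPRY20], and in UEOPL [BFG+25]. These results do not cover the undiscounted case, because the discount factors needed there have exponentially many digits.

Several of our tools have classical ancestors. The local problem at a state is a smoothed form of von Neumann's ratio game [Neu45]. Smoothed responses and homotopies for games appear in [MP95, HP04], and quantitative Newton continuation appears in [SS93]. Lemma 5.3 is a quantitative maximum principle in the style of M-functions [Rhe70]. Rounding with few possible outcomes is a known device; see, for example, [HK18].

### 1.2. Precision Embedding and Soft Comparison

Our focus on exponents is partly inspired by the language *Exact Real Computation* of Park et al. [PBC+24]. We use none of its theorems, but our construction has parallels with three of its design principles.

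First, integers enter the reals only through the precision embedding $p\mapsto 2^p$, and arithmetic on these integers is linear. Park et al. make this restriction to obtain a decidable specification logic. Here a similar restriction gives short certificates. Every unknown is an exponent, with a binary integer part and a short fractional part, and exponents are combined only linearly.

Second, exact comparison is replaced by overlapping tests, and rounding is multi-valued with finitely many outcomes. Our verifier only needs to tell whether two sums of positive terms are very close or noticeably different in ratio. Either answer is allowed in between.

Third, a real number is computed as a limit along a precision parameter. A similar parameter is the potential of our path.

Storing the values of the states in floating point would not be enough. Good play depends on differences of values, and these can be doubly exponentially smaller than the values themselves. We therefore make every difference an unknown of its own. With
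$$\sigma(t):=2^t-2^{-t},$$
an increasing bijection of $\mathbb R$, we write $v_i-v_j=\sigma(f_{ij})$ and store $f_{ij}$. The statement that the expected change of value is zero then becomes an equation between two positive sums, the upward drift and the downward drift. No subtraction is needed.

### 1.3. Main Contributions and Overviews

Our contributions are the following.

- A reduction to Unique End of Potential Line for any system of subtraction-free equations that satisfies an error bound along a parameter (Theorem 3.4).
- A smoothing of matrix games whose solution is stable in the exponents, however different the magnitudes of the entries are (Section 4).
- Membership in UEOPL for discounted games whose state-dependent discount rates have *exponents* written in binary (Theorem 5.7).
- Membership in UEOPL for limit-average and parity games, and hence for concurrent reachability games (Theorem 6.2), with a UP ∩ coUP bound for the gap problems (Corollary 6.3).

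Section 2 fixes the games, the search problem and the form of our equations. Section 3 is independent of games and constructs the path. Section 4 treats a single state. Section 5 assembles the equations of a whole game and proves their stability and soundness. Section 6 removes the discounting, and Section 7 lists further questions.

## 2. Preliminaries

We write $\lg$ for $\log_2$, $[n]$ for $\{1,\dots,n\}$, and $t^+$ for $\max(t,0)$. An unadorned norm is the maximum norm. Inequalities between matrices are entrywise.

### 2.1. Stochastic Games and Their Values

A **game** has states $[n]$ and actions $[m]$ for each of the players Max and Min. For each state $i$ and actions $a,b$, it specifies a rational reward $g_i(a,b)\in[0,1]$ and a rational distribution $\pi_i(\cdot\mid a,b)$ on $[n]$. Strategies may be randomized and may depend on the history. A strategy is **stationary** if it depends only on the current state.

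**Definition 2.1.** We consider three payoffs to Max.

1. The **limit-average** payoff is the lower limit of the average of the first $t$ rewards as $t\to\infty$.
2. Given priorities $\chi:[n]\to[k]$, the **parity** payoff is $1$ if the least priority seen infinitely often is even, and $0$ otherwise. As usual we may assume $k\le n+1$.
3. Given rates $\omega\in(0,1]^n$, the **discounted** payoff is defined as follows. After actions $a,b$ are chosen in state $i$, the play stops with probability $\omega_i/(1+\omega_i)$, and Max then receives $g_i(a,b)$. Otherwise the play continues according to $\pi_i$.

Reachability is the special case of parity in which the target is absorbing and has priority $2$, and all other states have priority $1$.

**Fact 2.2.**

(a) [Sha53] The discounted values form the unique solution $u$ of
$$(1+\omega_i)\,u_i=\operatorname{Val}_{a,b}\Big[\omega_i\,g_i(a,b)+\sum_j\pi_i(j\mid a,b)\,u_j\Big]\qquad(i\in[n]),$$
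where $\operatorname{Val}$ is the value of a matrix game. As the fixed point of a contraction, $u$ depends continuously on $\omega$.

(b) [BK76, MN81] The limit-average values exist. They are the limits, as $\lambda\to0$, of the discounted values with $\omega_i=\lambda$ for all $i$.

(c) [dAHM03, GZ05]; see also [ACSS24]. Give reward $1$ to states of even priority and reward $0$ to the others. Let $u(\lambda_1,\dots,\lambda_k)$ be the discounted values with $\omega_i=\lambda_{\chi(i)}$. Then the parity values are $\lim_{\lambda_1\to0}\cdots\lim_{\lambda_k\to0}u(\lambda)$.

To **approximate** the values means the following: given the game in binary and $\ell\ge1$ in unary, output a rational vector within $\varepsilon:=2^{-\ell}$ of the value vector.

### 2.2. Unique End of Potential Line

**Definition 2.3** [FGMS20]. An instance of UniqueEOPL consists of Boolean circuits $\mathsf S,\mathsf P$ from bit strings to bit strings of the same length, and a circuit $\mathsf V$ with natural-number values. They satisfy $\mathsf P(0)=0\ne\mathsf S(0)$ and $\mathsf V(0)=0$. A solution is any of the following:

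1. a string $x$ with $\mathsf P(\mathsf S(x))\ne x$;
2. a string $x$ with $x\ne\mathsf S(x)$, $\mathsf P(\mathsf S(x))=x$ and $\mathsf V(\mathsf S(x))\le\mathsf V(x)$;
3. a string $x\neq0$ with $\mathsf S(\mathsf P(x))\ne x$;
4. distinct strings $x,y$, neither fixed by $\mathsf S$, with $\mathsf V(x)=\mathsf V(y)$ or $\mathsf V(x)<\mathsf V(y)<\mathsf V(\mathsf S(x))$.

A problem is **in UEOPL** if one can map its inputs in polynomial time to such instances, and can recover a correct output from any solution in polynomial time. The class UEOPL is contained in PPAD ∩ PLS [FGMS20].

### 2.3. Posynomial Systems and Residuals

**Definition 2.4.** A **posynomial** in $y$ is a nonempty finite sum of terms $c\cdot2^{k+\alpha\cdot y}$. Here $c$ is a positive rational, $k$ is an integer, and $\alpha$ is a rational vector with $\|\alpha\|_1\le3$, all written in binary.

A **system** is a finite list of equations between posynomials in $y=(z,s)$, with unknowns $z\in\mathbb R^N$ and a parameter $s\in\mathbb R$. There may be more equations than unknowns.

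The **residual** of an equation $P=Q$ with positive sides is $\lg P-\lg Q$. We write $H(z,s)$ for the vector of residuals of a system.

**Lemma 2.5.** *For every system:*

*(a) $\|H(y+h)-H(y)\|\le6\|h\|$ and $\|H(y+h)-H(y)-H'(y)h\|\le4\|h\|^2$.*

*(b) For rational $y$, the entries of $H(y)$ and $H'(y)$ can be approximated within $2^{-d}$ in time polynomial in $d$ and in the sizes of the system and of $y$.*

*Proof.* (a) Give each term of a posynomial $P$ a probability proportional to its magnitude. The first derivative of $\lg P$ in direction $h$ is the mean of $\alpha\cdot h$. The second derivative is $\ln2$ times its variance. Both bounds follow from $|\alpha\cdot h|\le3\|h\|$.

(b) Let $x_0$ be the largest of the rational exponents $k+\alpha\cdot y$ in $P$. Then $2^{-x_0}P$ is a sum of terms $c\,2^x$ with $x\le0$, one of which has $x=0$. This sum lies between the least coefficient $c$ and the sum of all coefficients. Each $2^x$ can be approximated within $2^{-d'}$ in polynomial time, by returning $0$ when $x<-d'$. A polynomially large $d'$ gives $\lg P$ and the above probabilities to the required accuracy. ∎

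## 3. Following the Precision Parameter

**Definition 3.1.** Let $C,T$ be positive integers. A system is **$C$-stable on $[0,T]$** if there are points $z^*(s)$, for $s\in[0,T]$, such that $z^*(0)=0$, $\|z^*(s)\|\le C$, $H(z^*(s),s)=0$, and
$$\|H(z,s)\|\le1/C\quad\Longrightarrow\quad\|z-z^*(s)\|\le C\,\|H(z,s)\|\qquad\text{for all }z\in\mathbb R^N.$$

Fix such a system for this section. Polynomial time refers to the size of the system and the binary lengths of $C$, $T$ and all arguments. Put
$$\beta:=\frac1{40C},\qquad\Delta:=\frac{\beta}{18C}=\frac1{720C^2},\qquad\gamma:=\frac\Delta{N+1}.$$

### 3.1. Soft Test and Refinement

**Lemma 3.2.** *There are deterministic polynomial-time procedures $\mathtt{Near}$ and $\mathtt{Refine}$ such that, for all rational $z$, $s\in[0,T]$ and $\zeta>0$:*

*(a) $\mathtt{Near}(z,s)$ accepts if $\|z-z^*(s)\|\le\Delta$, and rejects if $\|z-z^*(s)\|>\beta$.*

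*(b) If $\|z-z^*(s)\|\le\beta$, then $\|\mathtt{Refine}(z,s,\zeta)-z^*(s)\|\le\zeta$.*

*Proof.* (a) Approximate $\|H(z,s)\|$ within $6\Delta$, and accept if the approximation is at most $12\Delta$. If $\|z-z^*(s)\|\le\Delta$, then $\|H(z,s)\|\le6\Delta$ and the test accepts. If the test accepts, then $\|H(z,s)\|\le18\Delta=\beta/C$, and stability gives $\|z-z^*(s)\|\le\beta$.

(b) Suppose $\|z-z^*(s)\|\le b$ for a known rational $b\le\beta$. By Lemma 2.5 we can compute a rational affine map $L$ with
$$\|L(h)-H(z+h,s)\|\le5b^2\qquad\text{whenever }\|h\|\le b.$$
Minimize $\|L(h)\|$ over $\|h\|\le b$ by linear programming. The point $z^*(s)-z$ is feasible, so the minimum is at most $5b^2$. The minimizer $h$ therefore satisfies $\|H(z+h,s)\|\le10b^2\le1/C$. By stability,
$$\|z+h-z^*(s)\|\le10Cb^2\le b/4.$$
Round $z+h$ to a grid of mesh $b/4$. The error is now at most $b/2$, and the bit length stays polynomial. Start with $b=\beta$ and repeat, halving $b$, until $b\le\zeta$. This takes polynomial time on all inputs. ∎

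### 3.2. From Multi-valued Rounding to a Unique Code

Different approximations of $z^*(s)$ may round to different grid points, whereas a line needs exactly one vertex for each $s$. We arrange that the rounding has at most $N+1$ possible outcomes. All of them can then be listed, and the first one chosen.

**Lemma 3.3.** *To each rational $s\in[0,T]$ one can assign a pair $\operatorname{code}(s)=(t,c)$, with $t\in\{0,\dots,N\}$, $c\in(\gamma\mathbb Z)^N$ and $\|c-z^*(s)\|\le\Delta$, such that:*

*(a) $\operatorname{code}(s)$ is computable in polynomial time from $s$ and any rational $z$ with $\|z-z^*(s)\|\le\beta$.*

*(b) It is decidable in polynomial time whether a given pair equals $\operatorname{code}(s)$.*

*Proof.* Let $\Lambda_t:=(t\gamma+\Delta\mathbb Z)^N$. Call $(t,c)$ *admissible* if $c\in\Lambda_t$, the test $\mathtt{Near}(c,s)$ accepts, and
$$\|\mathtt{Refine}(c,s,\gamma/8)-c\|\le\Delta/2-3\gamma/8.$$
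This is a polynomial-time predicate of $(s,t,c)$. For $c\in\Lambda_t$, Lemma 3.2 gives
$$\|c-z^*(s)\|\le\tfrac\Delta2-\tfrac\gamma2\ \Longrightarrow\ (t,c)\text{ is admissible}\ \Longrightarrow\ \|c-z^*(s)\|\le\tfrac\Delta2-\tfrac\gamma4.\tag{3.1}$$

An admissible pair exists. Indeed, the sets of midpoints $t\gamma+\Delta/2+\Delta\mathbb Z$, for $0\le t\le N$, partition $\Delta/2+\gamma\mathbb Z$. Each coordinate of $z^*(s)$ is therefore at distance less than $\gamma/2$ from at most one of these sets. There are $N$ coordinates and $N+1$ sets, so for some $t$ the first condition of (3.1) holds for a point $c\in\Lambda_t$.

By (3.1), each $t$ has at most one admissible $c$. Let $\operatorname{code}(s)$ be the admissible pair with the least $t$.

For (a), compute $y:=\mathtt{Refine}(z,s,\gamma/8)$. Every admissible $(t,c)$ satisfies $\|c-y\|<\Delta/2$, so $c$ is the unique nearest point of $\Lambda_t$ to $y$. It suffices to test one nearest point for each $t$.

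For (b), reject the pair $(t,c)$ if it is not admissible. Otherwise apply (a) with $z=c$ and compare. ∎

### 3.3. The Line

**Theorem 3.4.** *Given a system that is $C$-stable on $[0,T]$, with $C$ and $T$ in binary, one can construct in polynomial time a UniqueEOPL instance with exactly one solution. From that solution, $z^*(T)$ can be approximated within $2^{-d}$ in time polynomial in $d$ and the input size.*

*Proof.* The vertices are the pairs $(s,\operatorname{code}(s))$ with $s\in\Delta\mathbb Z\cap[0,T]$. Since $\|z^*(s)\|\le C$, they can be encoded by bit strings of a fixed polynomial length. By Lemma 3.3(b), they can be recognized in polynomial time. The vertex with $s=0$ can be computed from $z^*(0)=0$. Taking the bitwise exclusive or with its encoding, we may assume that it is the zero string.

Let $\operatorname{code}(s)=(t,c)$ and let $s'=s\pm\Delta$ lie in $[0,T]$. Lemma 2.5(a) gives $\|H(c,s')\|\le6\Delta$, so $\|c-z^*(s')\|\le6C\Delta\le\beta$. Hence $\operatorname{code}(s')$ can be computed from $c$.

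Let $\mathsf S$ move to the vertex at $s+\Delta$, let $\mathsf P$ move to the vertex at $s-\Delta$, and let $\mathsf V:=s/\Delta$. The map $\mathsf S$ fixes the last vertex and $\mathsf P$ fixes the first. Both maps fix every string that is not a vertex, and $\mathsf V$ is $0$ on such strings.

The vertices form a single line whose potentials are consecutive integers. There is thus no solution of types 2–4, and the only solution of type 1 is the vertex with $s=T$. Applying $\mathtt{Refine}$ to it gives the approximation. ∎

## 4. Equations for a Single State

Let $U,D$ be positive $m\times m$ matrices. They will be the upward and downward drifts at a state. Max wants the ratio of the two drifts to be large, and Min wants it to be small. Exact optimal strategies are unstable, so we smooth the ratio. The smoothing depends only on ratios of entries, which lets it work at all magnitudes at once.

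### 4.1. The Smoothed Ratio Game

Fix $0<\mu\le1/2$. For $t>0$ put
$$\phi(t):=t^{1-\mu},\qquad\psi(t):=\mu+(1-\mu)t.$$
Then $\phi\le\psi$ by concavity, and $\phi(1)=\psi(1)=1$.

**Definition 4.1.** For positive vectors $p,q\in\mathbb R^m$, let
$$\mathcal R(p,q):=\frac{\sum_{a,b}U_{ab}\,\phi(p_a)\,\psi(q_b)}{\sum_{a,b}D_{ab}\,\psi(p_a)\,\phi(q_b)},\qquad F(U,D):=\lg\,\inf_q\sup_p\mathcal R(p,q).$$
Abbreviate
$$A_a:=\sum_bU_{ab}\psi(q_b),\quad B_a:=\sum_bD_{ab}\phi(q_b),\quad A'_b:=\sum_aD_{ab}\psi(p_a),\quad B'_b:=\sum_aU_{ab}\phi(p_a).$$
The **local equations** for $p$, $q$ and $\rho>0$ are
$$\rho\,p_a^\mu B_a=A_a\quad(a\in[m]),\qquad q_b^\mu B'_b=\rho A'_b\quad(b\in[m]),\tag{4.1}$$
$$\sum_aB_ap_a=\sum_aB_a,\qquad\sum_bB'_bq_b=\sum_bB'_b.\tag{4.2}$$

The substitution $(U,D,p,q,\rho)\mapsto(D^{\mathsf T},U^{\mathsf T},q,p,1/\rho)$ inverts $\mathcal R$ and exchanges the left and right equations. We call it the *mirror*.

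Consider the numerator of $\mathcal R$ minus $\rho$ times its denominator:
$$\mathcal L_\rho(p,q):=\sum_a\big(A_a\,\phi(p_a)-\rho B_a\,\psi(p_a)\big).\tag{4.3}$$
The $a$-th summand is strictly concave in $p_a$. Its maximum is $\mu\rho B_a(\hat p_a-1)$, attained at
$$\hat p_a:=\big(A_a/(\rho B_a)\big)^{1/\mu}.$$
Consequently
$$\sup_p\mathcal R(p,q)\le\rho\iff\sum_aB_a\hat p_a\le\sum_aB_a.\tag{4.4}$$
When equality holds on the right, the supremum equals $\rho$ and is attained at $\hat p$.

**Lemma 4.2.** *Let all entries of $U$ and $D$ lie in $[2^{-R},2^R]$.*

*(a) The local equations have a solution. In every solution, $-4R/\mu\le\lg p_a,\lg q_b\le2R+\lg m$.*

*(b) If all residuals of $(p,q,\rho)$ are at most $\tau$ in absolute value, then $|\lg\rho-F(U,D)|\le2\tau$.*

*(c) $F(D,D)=0$. If $\tilde U\le2^EU$ and $\tilde D\ge2^{-E}D$, then $F(\tilde U,\tilde D)\le F(U,D)+2E$.*

*(d) For a solution, put $\delta_0:=|\lg\rho|+\mu(2R+\lg m)$. Then for all $a$ and $b$, respectively,*
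$$\sum_bU_{ab}\psi(q_b)\le2^{\delta_0}\sum_bD_{ab}\psi(q_b),\qquad\sum_aD_{ab}\psi(p_a)\le2^{\delta_0}\sum_aU_{ab}\psi(p_a).$$

*Proof.* (a) Given $q$, the left equations of (4.1) and (4.2) determine $\rho$ and $p$ uniquely and continuously. Namely, $\rho^{1/\mu}$ is the mean of the numbers $(A_a/B_a)^{1/\mu}$ with weights $B_a$, and $p=\hat p$. By (4.4), this $p$ maximizes $\mathcal R(\cdot,q)$, with maximum $\rho$.

The ratios $A_a/A_{a'}$ and $B_a/B_{a'}$ lie in $[2^{-2R},2^{2R}]$. Hence (4.2) gives $p_a\le m2^{2R}$ and $\max_ap_a\ge1$, and (4.1) gives $p_a/p_{a'}\ge2^{-4R/\mu}$. These are the claimed bounds on $p$, and they hold for every $q$.

By the mirror, each $p$ similarly determines a minimizer $q$ of $\mathcal R(p,\cdot)$, with the same bounds. Brouwer's theorem gives a pair of mutual best responses. At this pair both values of $\rho$ equal $\mathcal R(p,q)$, so all equations hold.

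(b) Apply (4.4) with $2^{2\tau}\rho$ in place of $\rho$. The corresponding maximizer satisfies $\hat p_a\le2^{-\tau/\mu}p_a\le2^{-\tau}p_a$, so $\sum_aB_a\hat p_a\le\sum_aB_a$. Thus $\mathcal R(\cdot,q)\le2^{2\tau}\rho$ everywhere. By the mirror, $\mathcal R(p,\cdot)\ge2^{-2\tau}\rho$ everywhere. The two bounds enclose $2^{F(U,D)}$.

(c) If $U=D$, then $p=q=(1,\dots,1)$ and $\rho=1$ form a solution, so (b) gives $F(D,D)=0$. The second claim follows from the corresponding pointwise inequality for $\mathcal R$.

(d) By (4.1), (a) and $\phi\le\psi$, we have $A_a=\rho p_a^\mu B_a\le2^{\delta_0}\sum_bD_{ab}\psi(q_b)$. The other inequality is the mirror of this one. ∎

### 4.2. Stability in the Exponents

The next bound does not depend on $R$. It therefore controls even those actions whose contribution to $\mathcal R$ is doubly exponentially small.

**Lemma 4.3.** *Fix $U,D,\rho$, and let $(9/\mu)^{2m+1}\tau\le1$. Suppose that at both $(p,q)$ and $(p',q')$ all residuals of (4.1) are at most $\tau$ in absolute value. Then*
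$$|\lg p_a-\lg p'_a|,\ |\lg q_b-\lg q'_b|\ \le\ (9/\mu)^{2m}\tau\qquad\text{for all }a,b.$$

*Proof.* We begin with an estimate in one variable. Write the $a$-th summand of (4.3) as a function $h(t)$ of $t=\lg(p_a/\hat p_a)$. Its derivative is a positive multiple of $2^t(2^{-\mu t}-1)$. By the mean value theorem, there is a constant $\kappa>0$ such that $-h'(t)/(\kappa t)\in[1/2,2]$ for $0<|t|\le1$. Hence
$$\kappa t^2/4\le h(0)-h(t)\le\kappa t^2\qquad(|t|\le1).$$
The function $h$ increases for $t<0$ and decreases for $t>0$. So for $0\le\theta<1/2$,
$$|t|\le\theta\ \text{ and }\ |t'-t|>3\theta\quad\Longrightarrow\quad h(t')<h(t).\tag{4.5}$$
The residual of the $a$-th left equation of (4.1) is exactly $\mu t$.

Now regard a pair $(p,q)$ as a point with $2m$ coordinates $\lg p_a,\lg q_b$. Each coordinate has its own equation in (4.1). The residual of that equation is $2$-Lipschitz in the remaining coordinates.

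Put $E_0:=0$ and $E_{k+1}:=3(\tau+2E_k)/\mu$, so that $E_k\le(9/\mu)^k\tau$. The $2m+1$ intervals $(E_k,E_{k+1}]$, for $0\le k\le2m$, are disjoint. One of them, with index $k$, contains none of the $2m$ absolute differences between the coordinates of $(p,q)$ and $(p',q')$. Let $I$ be the set of coordinates whose difference exceeds $E_{k+1}$. If $I$ is empty, all differences are at most $E_k\le E_{2m}$, and we are done.

Suppose $I$ is nonempty. Let $(p'',q'')$ agree with $(p',q')$ on $I$ and with $(p,q)$ elsewhere. Put $\theta:=E_{k+1}/3\le1/3$. At both $(p,q)$ and $(p'',q'')$, the residuals indexed by $I$ are at most $\tau+2E_k=\mu\theta$ in absolute value. The two points differ by more than $3\theta$ on $I$, and they agree elsewhere.

Apply (4.5) and its mirror to each summand, first at $(p,q)$ and then at $(p'',q'')$. This gives
$$\mathcal L_\rho(p'',q)\le\mathcal L_\rho(p,q)\le\mathcal L_\rho(p,q'')\le\mathcal L_\rho(p'',q'')\le\mathcal L_\rho(p'',q).$$
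Since $I$ is nonempty, at least one inequality is strict. This is a contradiction. ∎

## 5. Equations for a Discounted Game

In this section the input consists of a game, an accuracy $\varepsilon=2^{-\ell}$, and integers $K_i\ge0$ **in binary**. The discount rates are $\omega_i=2^{-K_i}$.

Add two terminal states, and let $V:=[n]\cup\{\top,\bot\}$. For $i,j\in[n]$ define the weights
$$w_i(j\mid a,b):=\pi_i(j\mid a,b),\qquad w_i(\top\mid a,b):=\omega_i\,g_i(a,b),\qquad w_i(\bot\mid a,b):=\omega_i\,(1-g_i(a,b)).$$
They sum to $1+\omega_i\in[1,2]$. After division by this sum they are transition probabilities, and the expected discounted payoff is the probability of reaching $\top$.

Put
$$K:=\max_iK_i,\qquad T:=(n+1)(K+\ell+4),\qquad\mu:=\frac{\varepsilon}{4(n+1)(n+m+7)\,T}.$$
The integers $T$ and $1/\mu$ have polynomially many bits, and $\mu(n+1)\le1$.

### 5.1. The System

The unknowns are $\xi_{ia}$ and $\eta_{ib}$, for $i\in[n]$ and $a,b\in[m]$, together with one unknown $f_{ij}$ for each unordered pair of distinct states in $V$. We use the conventions $f_{ji}=-f_{ij}$ and $f_{ii}=0$. Define
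$$U^i_{ab}(f):=\sum_{j\in V}w_i(j\mid a,b)\,2^{f_{ji}},\qquad D^i_{ab}(f):=\sum_{j\in V}w_i(j\mid a,b)\,2^{f_{ij}},\qquad r_i(f):=\mu\sum_{j\in V}f_{ij}.$$
The first two are defined for $i\in[n]$, and the third also for $i=\top$.

**Definition 5.1.** The **system of the game** has the following equations.

- **(S1)** For all distinct $i,j,k\in V$:
$$2^{f_{ij}}+2^{f_{jk}}+2^{f_{ki}}=2^{f_{ji}}+2^{f_{kj}}+2^{f_{ik}}.$$
- **(S2)** For each $i\in[n]$: the local equations (4.1) and (4.2), with $U=U^i(f)$, $D=D^i(f)$, $\rho=2^{r_i(f)}$, $p_a=2^{\xi_{ia}}$ and $q_b=2^{\eta_{ib}}$.
- **(S3)** $2^{r_\top(f)}=2^{\mu s}$.

After expanding products and omitting zero terms, this is a system in the sense of Definition 2.4. It is computable in polynomial time.

Equations (S1) say that the numbers $\sigma(f_{ij})$ are differences $v_i-v_j$. Equations (S2) nearly balance the two drifts at each state. The small imbalance $r_i$ provides stability. Equation (S3) pulls $v_\top$ away from $v_\bot$ as $s$ grows. Relative to $v_\top-v_\bot$, the resolution of the encoding then shrinks exponentially in $s$, so $s$ is a precision parameter.

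A **configuration** is a vector $v\in\mathbb R^V$ with $v_\bot=0$. We write $f(v)_{ij}:=\sigma^{-1}(v_i-v_j)$. Directly from the definition of $\sigma$,
$$t^+\le2^{\sigma^{-1}(t)}\le t^++1.\tag{5.1}$$
Finally, put
$$G_i(f):=F\big(U^i(f),D^i(f)\big)-r_i(f)\quad(i\in[n]),\qquad G_\top(f):=\mu s-r_\top(f).$$
By Lemma 4.2(c), each of these functions is $3$-Lipschitz in $f$.

### 5.2. Stability

We first show that an approximate solution of (S1) is close to a configuration.

**Lemma 5.2.** *Let $\kappa:=2^{2n+4}$ and $\tau\le1/\kappa$. If all residuals of (S1) at $f$ are at most $\tau$ in absolute value, then $\|f-f(v)\|\le\kappa\tau$ for some configuration $v$.*

*Proof.* Put $d_{ij}:=\sigma(f_{ij})$. From $2^\tau-1\le\tau$ and (5.1) we obtain
$$|d_{ij}+d_{jk}+d_{ki}|\le\tau\,(3+|d_{ij}|+|d_{jk}|+|d_{ki}|).\tag{5.2}$$
Take a minimum spanning tree of the complete graph on $V$ with weights $|d_{ij}|$. Define $v$ by $v_\bot=0$ and $v_i-v_j=d_{ij}$ on the tree edges.

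Fix $i\ne j$, and let $i=i_0,\dots,i_l=j$ be the tree path, where $l\le n+1$. Put $W:=1+|d_{ij}|$. By minimality, every edge on the path has weight at most $W-1$. Let
$$e_t:=|d_{i_0i_t}-(v_{i_0}-v_{i_t})|.$$
Then $e_1=0$ and $|d_{i_0i_t}|\le t(W-1)+e_t$. For $1\le t<l$, inequality (5.2) for the triangle $i_0,i_t,i_{t+1}$ gives
$$e_{t+1}\le e_t+\tau\big((2t+2)W+e_t+e_{t+1}\big).$$
Since $\tau\le1/3$, it follows that $e_{t+1}\le2e_t+3(n+1)\tau W$. Hence $e_l\le3\cdot4^n\tau W\le W/2$.

The derivative of $\sigma^{-1}$ at $d$ is $1/(\ln2\cdot\sqrt{d^2+4})$. Between $d_{ij}$ and $v_i-v_j$ we have $|d|+2\ge W/2$, so this derivative is at most $5/W$. Therefore $|f_{ij}-f(v)_{ij}|\le15\cdot4^n\tau\le\kappa\tau$. ∎

**Lemma 5.3.** *Fix $s$. Let $v,v'$ be configurations with $|G_i(f(v'))-G_i(f(v))|\le\tau$ for all $i\ne\bot$. Then $\|f(v')-f(v)\|\le(4/\mu)^{n+1}\tau$.*

*Proof.* Put $c_i:=v'_i-v_i$ and $h_{ij}:=f(v')_{ij}-f(v)_{ij}$. Then $h_{ij}$ has the sign of $c_i-c_j$.

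List the states with $c_i>0$ in order of non-increasing $c_i$. There are at most $n+1$ of them, and $\bot$ is not among them. Put $E_0:=0$ and $E_k:=(3E_{k-1}+\tau)/\mu$, so that $E_k\le(4/\mu)^k\tau$. We show by induction that the $k$-th listed state $i$ satisfies $|h_{ij}|\le E_k$ for all $j$.

Write $E:=E_{k-1}$. If $j$ is listed before $i$, then $|h_{ij}|\le E$ by induction. For every other $j$ we have $c_j\le c_i$, so $h_{ij}\ge0$. Thus $h_{ij}\ge-E$ for all $j$.

By Lemma 4.2(c), the first term of $G_i$ increases by at most $2E$ in passing from $v$ to $v'$. For $i=\top$ it does not change. Hence
$$\mu\sum_jh_{ij}\le2E+\tau.$$
Each single $h_{ij}$ is therefore at most $(2E+\tau)/\mu+nE\le E_k$. This completes the induction.

Exchanging $v$ and $v'$ gives the same bound for the states with $c_i<0$. Finally, if $c_i=c_j=0$, then $h_{ij}=0$. ∎

**Lemma 5.4.** *For each $s\in[0,T]$ there is a configuration $v$ with $G_i(f(v))=0$ for all $i\ne\bot$. It can be chosen so that*
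$$0\le v_i\le v_\top\le\sigma(s)\quad(i\in V),\qquad f(v)_{\top\bot}\ge s/(n+1).$$

*Proof.* For $s=0$ take $v=0$. Otherwise let each $v_i$ with $i\neq\bot$ range over $[0,\sigma(s)]$.

Suppose $v_i=0$. Then $f_{ij}\le0$ for all $j$. For $i\in[n]$ this gives $U^i\ge D^i$, so $G_i\ge0$ by Lemma 4.2(c). For $i=\top$, the inequality $G_\top\ge0$ is immediate.

Suppose $v_i=\sigma(s)$. Then $f_{ij}\ge0$ for all $j$, and $f_{i\bot}=s$. In the same way, $G_i\le0$.

The Poincaré–Miranda theorem now gives a common zero $v$. If a state $i\in[n]$ had maximal $v_i$ and $v_i>v_\top$, then $U^i\le D^i$ and $r_i>0$, so that $G_i<0$. Hence $v_\top$ is maximal. Finally, $G_\top=0$ gives $s=\sum_jf_{\top j}\le(n+1)f_{\top\bot}$. ∎

**Proposition 5.5.** *The system of the game is $C$-stable on $[0,T]$, with $C:=(9/\mu)^{2n+2m+5}$.*

*Proof.* Given $s$, take $v$ from Lemma 5.4 and put $f^*:=f(v)$. Then $\|f^*\|\le T$, so Lemma 4.2 applies at each state with $R=T+1$.

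Choose a solution of the local equations at each state $i$. By Lemma 4.2(b) and $G_i(f^*)=0$, it has $\lg\rho=r_i(f^*)$. We thus obtain a solution $z^*(s)=(f^*,\xi^*,\eta^*)$ of the whole system. For $s=0$ we choose $z^*(0)=0$, which is a solution because $U^i(0)=D^i(0)$. By Lemma 4.2(a), $\|z^*(s)\|\le4(T+1)/\mu\le C$.

Now let $z=(f,\xi,\eta)$ satisfy $\tau:=\|H(z,s)\|\le1/C$.

By Lemma 4.2(b) and (S3), we have $|G_i(f)|\le2\tau$ for all $i\ne\bot$. Lemma 5.2 gives a configuration $v'$ with $\|f-f(v')\|\le\kappa\tau$. Then $|G_i(f(v'))|\le2\tau+3\kappa\tau\le4\kappa\tau$. By Lemma 5.3,
$$\|f-f^*\|\le\tau':=5\kappa\,(4/\mu)^{n+1}\tau.$$

The residuals of (4.1) are $3$-Lipschitz in $f$. At $(f^*,\xi,\eta)$ they are therefore at most $\tau+3\tau'\le4\tau'$ in absolute value. Since $20\kappa\le9^{n+3}$,
$$(9/\mu)^{2m+1}\cdot4\tau'\le C\tau\le1.$$
Lemma 4.3 applies at each state and gives $\|(\xi,\eta)-(\xi^*,\eta^*)\|\le C\tau$. Since also $\tau'\le C\tau$, we conclude that $\|z-z^*(s)\|\le C\tau$. ∎

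### 5.3. Soundness

The equations balance the drifts only up to a small relative error, and a play may last doubly exponentially long. We must show that the errors do not accumulate. The reason is that a slightly convex rescaling of the values absorbs them.

**Proposition 5.6.** *Let $v$ and $(f^*,\xi^*,\eta^*)$ be as in Proposition 5.5, for $s=T$. Let $x$ be a stationary strategy of Max whose weights, before normalization, are within a factor $2^\mu$ of $\psi(2^{\xi^*_{ia}})$. Let $y$ be a strategy of Min obtained in the same way from $\eta^*$. From every state $i$:*

- *$x$ guarantees an expected payoff of at least $v_i/v_\top-\varepsilon/2$;*
- *$y$ guarantees an expected payoff of at most $v_i/v_\top+\varepsilon/2$.*

*Proof.* Put $\delta:=\mu(n+m+7)T$, so that $(n+1)\delta=\varepsilon/4$. We have $|r_i(f^*)|\le\mu(n+1)T$ and $R=T+1$. Hence $\delta_0+2\mu\le\delta$ in Lemma 4.2(d). For all $i$ and $b$, that lemma gives
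$$\sum_ax_{ia}D^i_{ab}(f^*)\le2^\delta\sum_ax_{ia}U^i_{ab}(f^*).$$
Let $J\in V$ be the random next state when Max plays $x$ in state $i$ and Min plays $b$. By (5.1),
$$\mathbb E\,(v_i-v_J)^+\le2^\delta\big(\mathbb E\,(v_J-v_i)^++1\big).\tag{5.3}$$

Let $0=t_0<t_1<\dots<t_L=v_\top$ be the distinct entries of $v$, where $L\le n+1$. Let $h$ be the continuous function on $[0,v_\top]$ with $h(0)=0$ and slope $2^{k\delta}$ on $[t_k,t_{k+1}]$. Put $\theta:=2^{(n+1)\delta}\le1+\varepsilon/4$. Then $t\le h(t)\le\theta t$.

If $v_i=t_k$, then for every $j$,
$$h(v_j)-h(v_i)\ge2^{k\delta}(v_j-v_i)^+-2^{(k-1)\delta}(v_i-v_j)^+.$$
Taking expectations and using (5.3), we obtain
$$\mathbb E\,h(v_J)-h(v_i)\ge-2^{k\delta}\ge-\theta.$$

This holds in every round, whatever Min does. The expected number of rounds is at most $1+2^K$. Summing over the rounds of a play from $i$ gives
$$\theta v_\top\Pr[\text{reach }\top]\ \ge\ h(v_\top)\Pr[\text{reach }\top]\ \ge\ v_i-\theta\,(1+2^K).$$
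By Lemma 5.4, $v_\top\ge\sigma(K+\ell+4)\ge2^{K+\ell+3}$. Therefore
$$\Pr[\text{reach }\top]\ge\frac{v_i}{v_\top}-(\theta-1)-\frac{1+2^K}{v_\top}\ge\frac{v_i}{v_\top}-\frac\varepsilon2.$$

For $y$, use the other inequality of Lemma 4.2(d), and apply the same argument to $v_\top-v$ and the probability of reaching $\bot$. ∎

**Theorem 5.7.** *Approximating the discounted values for rates $\omega_i=2^{-K_i}$, with the $K_i$ given in binary, is in UEOPL. The instance constructed has exactly one solution. This solution also yields $\varepsilon$-optimal stationary strategies for both players, with weights in floating-point notation.*

*Proof.* The number $C$ in Proposition 5.5 has polynomially many bits. Apply Theorem 3.4, and compute $z^*(T)$ within $\mu/2$ from the unique solution.

The function $\xi\mapsto\lg\psi(2^\xi)$ is $1$-Lipschitz. We can therefore compute floating-point weights that satisfy the hypothesis of Proposition 5.6. By that proposition, the resulting strategies are $\varepsilon$-optimal, and the value of state $i$ is within $\varepsilon/2$ of $v_i/v_\top$.

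By (5.1), the number $2^{f^*_{i\bot}-f^*_{\top\bot}}\le1$ is within $1/v_\top\le\varepsilon/8$ of $v_i/v_\top$. We know its exponent within $\mu\le\varepsilon/8$, so we can compute it within $\varepsilon/4$. The total error is less than $\varepsilon$. ∎

## 6. Limit-Average and Parity Games

It remains to choose the discount rates. Quantitative statements of the following kind appear in [HKL+11, Oli21] for one rate and in [ACSS24] for several. We include a proof of the form we need.

**Lemma 6.1.** *Let a game and a map $\chi:[n]\to[k]$ with $k\le n+1$ be given. Let $u(\lambda)$ be the discounted values with $\omega_i=\lambda_{\chi(i)}$, and let $u^*:=\lim_{\lambda_1\to0}\cdots\lim_{\lambda_k\to0}u(\lambda)$. Given $\ell$ in unary, one can compute in polynomial time binary integers $L_1,\dots,L_k\ge0$ with*
$$\|u(2^{-L_1},\dots,2^{-L_k})-u^*\|\le2^{-\ell}.$$

*Proof.* See Appendix A. ∎

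**Theorem 6.2.** *Approximating the values of limit-average stochastic games and of concurrent parity games is in UEOPL, and hence in PPAD ∩ PLS. In particular, this holds for concurrent reachability games. The instances constructed have exactly one solution.*

*Proof.* By Fact 2.2(b) and (c), the values in question have the form $u^*$, with $k=1$ in the limit-average case. Apply Lemma 6.1 with $\ell+1$. Then apply Theorem 5.7 with $\ell+1$ and $K_i:=L_{\chi(i)}$. The two errors add up to at most $2^{-\ell}$. ∎

**Corollary 6.3.** *Consider inputs consisting of a limit-average or parity game, a state, a rational threshold $t$, and $\ell$ in unary. Some language in UP ∩ coUP contains every input whose value exceeds $t+2^{-\ell}$, and contains no input whose value is below $t-2^{-\ell}$. Consequently, approximating the value is not NP-hard unless NP = coNP.*

*Proof.* Let the language consist of the inputs for which the approximation obtained from the unique solution in Theorem 6.2 is at least $t$. That solution has polynomial length and can be checked in polynomial time. It is an unambiguous certificate both for membership and for non-membership.

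A polynomial-time computation with an approximation oracle can likewise be simulated by guessing and checking the unique solution for each query. Any language decided in this way, for every valid oracle, lies in NP ∩ coNP. ∎

## 7. Conclusion and Future work

We have described the approximate solution of a stochastic game as the unique solution of a subtraction-free system whose unknowns are exponents. In these coordinates, both the length of the solution path and its condition number are singly exponential. Soft comparisons suffice to verify and follow the path, and no oracle is needed.

Several questions remain.

- **Running Time:** The line has exponential length, so we do not obtain a polynomial-time algorithm. It would be interesting to know when much longer steps in the precision parameter are possible.
- **Turn-based Games:** Simple stochastic games are a special case of our problem. We do not know whether there is a polynomial-time reduction in the other direction.
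- **Strategies with Memory:** Theorem 5.7 yields strategies for the discounted games. For limit-average and parity objectives, nearly optimal play can require unbounded memory, and Theorem 6.2 yields only the values.
- **Other Stable Systems:** Theorem 3.4 does not refer to games. It may apply to other problems whose solutions have doubly exponential magnitudes but are stable under relative perturbations.

## References

- [ACSS24] A. Asadi, K. Chatterjee, R. Saona, J. Svoboda. Concurrent stochastic games with stateful-discounted and parity objectives: complexity and algorithms. *FSTTCS*, 2024.
- [BFG+25] E. Batziou, J. Fearnley, S. Gordon, R. Mehta, R. Savani. Monotone contractions. *STOC*, 2025.
- [BIT24] S. Bose, R. Ibsen-Jensen, P. Totzke. Bounded-memory strategies in partial-information games. *LICS*, 2024.
- [BK76] T. Bewley, E. Kohlberg. The asymptotic theory of stochastic games. *Math. Oper. Res.* 1, 1976.
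- [BPR06] S. Basu, R. Pollack, M.-F. Roy. *Algorithms in Real Algebraic Geometry*. Second edition, Springer, 2006.
- [CMJ04] K. Chatterjee, R. Majumdar, M. Jurdziński. On Nash equilibria in stochastic games. *CSL*, 2004.
- [Con92] A. Condon. The complexity of stochastic games. *Inform. and Comput.* 96, 1992.
- [dAHM03] L. de Alfaro, T. A. Henzinger, R. Majumdar. Discounting the future in systems theory. *ICALP*, 2003.
- [dAM04] L. de Alfaro, R. Majumdar. Quantitative solution of omega-regular games. *J. Comput. System Sci.* 68, 2004.
- [EPRY20] K. Etessami, C. Papadimitriou, A. Rubinstein, M. Yannakakis. Tarski's theorem, supermodular games, and the complexity of equilibria. *ITCS*, 2020.
- [EY08] K. Etessami, M. Yannakakis. Recursive concurrent stochastic games. *Log. Methods Comput. Sci.* 4(4), 2008.
- [EY10] K. Etessami, M. Yannakakis. On the complexity of Nash equilibria and other fixed points. *SIAM J. Comput.* 39, 2010.
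- [FGMS20] J. Fearnley, S. Gordon, R. Mehta, R. Savani. Unique end of potential line. *J. Comput. System Sci.* 114, 2020.
- [FM13] S. K. S. Frederiksen, P. B. Miltersen. Approximating the value of a concurrent reachability game in the polynomial time hierarchy. *ISAAC*, 2013.
- [Gil57] D. Gillette. Stochastic games with zero stop probabilities. *Contributions to the Theory of Games III*, 1957.
- [GZ05] H. Gimbert, W. Zielonka. Discounting infinite games but how and why? *Electron. Notes Theor. Comput. Sci.* 119, 2005.
- [HK18] W. M. Hoza, A. R. Klivans. Preserving randomness for adaptive algorithms. *RANDOM*, 2018.
- [HKL+11] K. A. Hansen, M. Koucký, N. Lauritzen, P. B. Miltersen, E. P. Tsigaridas. Exact algorithms for solving stochastic games. *STOC*, 2011.
- [HKM09] K. A. Hansen, M. Koucký, P. B. Miltersen. Winning concurrent reachability games requires doubly-exponential patience. *LICS*, 2009.
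- [HP04] P. J.-J. Herings, R. Peeters. Stationary equilibria in stochastic games: structure, selection, and computation. *J. Econom. Theory* 118, 2004.
- [MN81] J.-F. Mertens, A. Neyman. Stochastic games. *Internat. J. Game Theory* 10, 1981.
- [MP95] R. D. McKelvey, T. R. Palfrey. Quantal response equilibria for normal form games. *Games Econom. Behav.* 10, 1995.
- [Neu45] J. von Neumann. A model of general economic equilibrium. *Rev. Econom. Stud.* 13, 1945.
- [Oli21] M. Oliu-Barton. New algorithms for solving zero-sum stochastic games. *Math. Oper. Res.* 46, 2021.
- [PBC+24] S. Park, F. Brauße, P. Collins, S. Kim, M. Konečný, G. Lee, N. Müller, E. Neumann, N. Preining, M. Ziegler. Semantics, specification logic, and Hoare logic of exact real computation. *Log. Methods Comput. Sci.* 20(2:17), 2024. arXiv:1608.05787.
- [Rhe70] W. C. Rheinboldt. On M-functions and their application to nonlinear Gauss–Seidel iterations and to network flows. *J. Math. Anal. Appl.* 32, 1970.
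- [Sha53] L. S. Shapley. Stochastic games. *Proc. Nat. Acad. Sci. USA* 39, 1953.
- [Sol03] E. Solan. Continuity of the value of competitive Markov decision processes. *J. Theoret. Probab.* 16, 2003.
- [SS93] M. Shub, S. Smale. Complexity of Bézout's theorem I: geometric aspects. *J. Amer. Math. Soc.* 6, 1993.

## Appendix A. Proof of Lemma 6.1

We use the following consequence of quantitative quantifier elimination over the reals.

**Fact A.1** [BPR06, Theorem 14.16]. There is an absolute constant $c$ with the following property. Let $\Phi$ be an existential formula of length $M\ge2$ over the ordered field of reals, built from polynomials of degree at most $2$ with binary integer coefficients. Then $\Phi$ is equivalent to a quantifier-free formula with integer coefficients in which the number of polynomials, their degrees, and the bit lengths of their coefficients are all at most $2^{M^c}$.

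*Proof of Lemma 6.1.* Fix a state $i$. By Fact 2.2(a), the graph of $u_i$ on $(0,1]^k$ is defined by an existential formula of polynomial length and degree $2$. The formula quantifies over the other values and over optimal strategies in the matrix games. In particular, $u_i$ is bounded and semialgebraic, so its iterated limit exists.

Eliminate the quantifiers, and let $\Pi(\lambda,X)$ be the product of all nonzero polynomials in the resulting formula. The graph has empty interior, so at each of its points one of these polynomials vanishes. Thus
$$\Pi(\lambda,u_i(\lambda))=0\qquad\text{for all }\lambda\in(0,1]^k.$$
By Fact A.1, we can compute in polynomial time a power of two $d$, independent of $i$, such that $\Pi$ has total degree at most $d$ and the absolute values of its coefficients sum to at most $2^d$. The polynomial $\Pi$ itself is never computed.

Put
$$L_1:=d\,(\ell+2+\lg d),\qquad L_{j+1}:=(d+1)L_j,\qquad\theta:=2^{-L_1}.$$
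These integers $L_j$ have polynomially many bits. Consider the region
$$\Omega:=\{\lambda:\ 0<\lambda_1\le\theta,\ \ 0<\lambda_{j+1}\le\lambda_j^{\,d+1}\text{ for }1\le j<k\}.$$
It is convex in logarithmic coordinates, and hence connected. It contains $(2^{-L_1},\dots,2^{-L_k})$. Taking the limits one at a time shows that $u_i^*$ lies in the closure of $u_i(\Omega)$. By continuity $u_i(\Omega)$ is an interval, so it suffices to bound its length by $2^{-\ell}$.

Write $\Pi=\sum_\alpha\lambda^\alpha\,\Pi_\alpha(X)$. Among the exponents with $\Pi_\alpha\ne0$, let $\alpha^0$ be the least in the lexicographic order that compares the last coordinate first. Let $\alpha$ be another such exponent, and let $j$ be the last coordinate where the two differ. On $\Omega$ we have
$$\lambda^{\alpha-\alpha^0}\le\lambda_1\le\theta\quad\text{if }j=1,\qquad\lambda^{\alpha-\alpha^0}\le\lambda_j\,\lambda_{j-1}^{-d}\le\lambda_{j-1}\le\theta\quad\text{if }j>1.$$
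Divide the equation $\Pi(\lambda,u_i(\lambda))=0$ by $\lambda^{\alpha^0}$. Since $0\le u_i\le1$, we obtain
$$|\Pi_{\alpha^0}(u_i(\lambda))|\le2^d\theta<1\qquad(\lambda\in\Omega).$$

The polynomial $\Pi_{\alpha^0}$ is nonzero and has integer coefficients. It is therefore nonconstant, and its leading coefficient has absolute value at least $1$. Hence $u_i(\lambda)$ lies within $(2^d\theta)^{1/d}=2\theta^{1/d}$ of one of its at most $d$ complex roots. The interval $u_i(\Omega)$ is thus covered by at most $d$ intervals of length $4\theta^{1/d}$. Its length is at most $4d\,\theta^{1/d}=2^{-\ell}$. ∎
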